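\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Ai}{A_{\mathrm{iso}}}
\newcommand{\Ah}{A_{\mathrm{htp}}}
\newcommand{\Ac}{A_{\mathrm{cov}}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title{Area Minimizing Hypersurfaces in Isotopy Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we extend the Meeks-Simon-Yau regularity theorem to manifolds of every dimension greater than three. We show that each area minimizing sequence in an isotopy class of hypersurfaces subconverges to an embedded minimal hypersurface with multiplicity, which is smooth outside a set of codimension seven. Moreover, the least area in the isotopy class equals the least area in the homotopy class. This gives higher dimensional versions of the embeddedness and disjointness theorems of Meeks-Yau and Freedman-Hass-Scott. The two least areas also agree for oriented submanifolds whose dimension and codimension are both at least three. Our last example shows that both the equality and the regularity fail in codimension two.
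\end{abstract}

\maketitle

\section{Introduction}

In this paper, we minimize area among embedded hypersurfaces of a fixed isotopy type in a manifold of dimension at least four. In dimension three, this problem is well understood. Meeks and Yau proved that a least area disk spanning a simple closed curve in the boundary of a mean convex $3$-manifold is embedded \cite{MY1,MY2}. Freedman, Hass and Scott proved embeddedness and disjointness theorems for least area incompressible surfaces \cite{FHS}. Almgren and Simon minimized area among embedded disks \cite{AS}, and Meeks, Simon and Yau showed that minimizing in any isotopy class of surfaces produces a smooth embedded minimal surface with multiplicity \cite{MSY}. The examples of Coskunuzer \cite{Co1} show that embeddedness, disjointness and additivity of least area can all fail when the class of competitors is changed.

These theorems are proved by cutting along curves and exchanging disks, and so their proofs are confined to surfaces. For domains of dimension at least three, White reduced the least area problem for \emph{maps} to a homological problem \cite{Wh1,Wh2}. His homotopies need not stay embedded, so they do not determine the least area in an isotopy class. To our knowledge, the isotopy problem for hypersurfaces in higher dimensions has been treated only under symmetry assumptions (see \cite{WWZ}).

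Our first result computes the least area (Theorem \ref{formula}). Let $\Sigma$ be a compact hypersurface of dimension $d\geq3$ in a compact Riemannian manifold $M$, with $\partial\Sigma\subset\partial M$. It may be disconnected or one-sided, and we assume nothing about fundamental groups. We show that
$$\inf_{\text{isotopy class of }\Sigma}\text{Area}\ =\ \inf_{\text{homotopy class of }\Sigma}\text{Area}\ =\ \sum_S \Ac(S).$$
Here $S$ runs over the components of $\Sigma$, and $\Ac(S)$ is the least mass in the mod $2$ homology class of $S$ in the cover of $M$ determined by $\pi_1(S)$. In particular, the least area is additive over disjoint hypersurfaces. The same formula holds with integer coefficients for oriented submanifolds of codimension at least three.

Our second result is the regularity theorem (Theorem \ref{regularity}). If $\partial M$ is empty or strictly mean convex, then every limit of a minimizing sequence in the isotopy class of a hypersurface is an embedded minimal hypersurface with integer multiplicities. It is smooth when $d\leq 6$, and its singular set has dimension at most $d-7$ in general. It follows that least area maps homotopic to an embedding are embedded, apart from multiplicity, the singular set, and pieces of zero area (Corollary \ref{embedded}).

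Next, we consider the embedded Plateau problem in $\BR^{d+1}$ with no convexity assumption on the boundary. For an unknotted sphere $\Gamma$ of dimension $d-1\geq2$, the infimum of the areas of embedded balls spanning $\Gamma$ is the area of the absolutely area minimizing hypersurface (Theorem \ref{plateau}). Thus the limit is regular, but it need not have the topology of the competitors.

Finally, codimension two is a real exception. For every $d\geq2$, we give an isotopy class in a $(d+2)$-manifold whose least area is strictly larger than that of the homotopy class. All of its minimizing sequences converge to four sheets meeting along a singular set of dimension $d-1$ (Theorem \ref{clasp}).

Several ideas in the proof are borrowed. Pushing onto a skeleton, so that unwanted topology has no area, comes from the Federer-Fleming deformation theorem and from \cite{Wh1,Wh2}. Removing crossings between the lifts of a hypersurface goes back to \cite{MY1,FHS}, and its relation to trees to \cite{Du,NSSS}. The retraction in Lemma \ref{retraction} is an explicit equivariant form of a case of Bandelt's theorem \cite{Ba} (compare \cite{La}). The step which turns these tools into an isotopy is to move the dual graph of a triangulation instead of the hypersurface. This is possible because arcs do not knot in dimensions four and higher.

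Section 2 contains the definitions and the standard facts we need. We prove the formula in Section 3 and the regularity theorem in Section 4. Section 5 treats the Plateau problem in Euclidean space, and Section 6 contains the example in codimension two.

\section{Preliminaries}

Throughout, $M$ is a compact connected smooth Riemannian $m$-manifold, possibly with boundary. We let $\Sigma\subset M$ be a compact smooth $d$-dimensional submanifold which meets $\partial M$ transversally, exactly in $\Gamma=\partial\Sigma$. Its components are $S_1,\dots,S_J$. We write $|\cdot|$ for $d$-dimensional area. For a Lipschitz map $f$ from a $d$-manifold to $M$, the \emph{area measure} $\mu_f$ is the image under $f$ of the Jacobian times the volume measure. The area of $f$ is $\mu_f(M)$.

\begin{defn}
An \emph{isotopy} is a smooth path of diffeomorphisms of $M$ which starts at the identity and fixes $\partial M$ pointwise. The infimum of area among submanifolds isotopic to $\Sigma$ is $\Ai(\Sigma)$. A \emph{minimizing sequence} is a sequence of such submanifolds whose areas tend to $\Ai(\Sigma)$. The infimum of area among Lipschitz maps $\Sigma\to M$ homotopic to the inclusion relative to $\Gamma$ is $\Ah(\Sigma)$.
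\end{defn}

A \emph{chain} is a compactly supported flat chain of finite mass \cite{Fe}. The coefficients are $\BZ_2$ when $m=d+1$. Otherwise they are $\BZ$, and $\Sigma$ is assumed to be oriented. The mass of $T$ is $\M(T)$, and its mass measure is $\|T\|$.

\begin{defn}
Let $p_j:\wh M_j\to M$ be the cover corresponding to the image of $\pi_1(S_j)$ in $\pi_1(M)$. Let $\wh S_j\subset\wh M_j$ be the distinguished lift of $S_j$, so that $\pi_1(\wh S_j)\to\pi_1(\wh M_j)$ is onto. A chain $T_j$ in $\wh M_j$ is \emph{admissible} if $T_j=\wh S_j+\partial W_j$ for a chain $W_j$. The infimum of the masses of admissible chains is $\Ac(S_j)$.
\end{defn}

A homotopy of $S_j$ lifts to $\wh M_j$, where it gives a homology. Hence
\begin{equation}\label{easy}
\sum_j\Ac(S_j)\ \leq\ \Ah(\Sigma)\ \leq\ \Ai(\Sigma).
\end{equation}

\begin{defn}
A finite measure $\nu$ on $M$ is \emph{attainable} if there are submanifolds isotopic to $\Sigma$ whose area measures converge weakly to a measure $\mu\leq\nu$. We let $\D$ be the set of smooth maps $M\to M$ which are $C^1$ limits of diffeomorphisms isotopic to the identity.
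\end{defn}

By weak compactness and a diagonal argument, a weak limit of attainable measures is attainable. The set $\D$ is closed under composition. If $\Sigma'$ is isotopic to $\Sigma$ and $\psi\in\D$, then $\mu_{\psi|\Sigma'}$ is attainable.

We will use polyhedral approximation in the following form. Fix a collar of $\partial M$ in which $\Sigma$ is a product. Let $\Omega$ be $M$ with a thin part of this collar removed, and let $\Omega=M$ if $M$ is closed. We call admissible chains $T_j=\wh S_j+\partial W_j$ \emph{simplicial} if some such $\Omega$ has a smooth triangulation $K$ for which $\Sigma\cap\Omega$ is a subcomplex and each $W_j$ is a finite simplicial chain of the lifted triangulation.

\begin{lem}\label{approx}
For any admissible chains $T_j$, the measure $\sum_j(p_j)_\#\|T_j\|$ is a weak limit of the corresponding measures of simplicial admissible chains.
\end{lem}

\begin{proof}
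Compress $M$ onto $\Omega$ along the collar, and apply the lift of this map to $W_j$. The new admissible chain is the compressed $T_j$ together with the part of $\wh S_j$ over the removed collar. Its mass measure tends to $\|T_j\|$ as that collar shrinks. Now fix a smooth triangulation of $(\Omega,\Sigma\cap\Omega)$. By the standard polyhedral approximation theorem \cite[4.2.19--4.2.26]{Fe}, the part of the chain over $\Omega$ is a flat limit of homologous piecewise linear chains with the same boundary and with converging masses. Their mass measures then converge. Finally, subdivide so that the projections of the piecewise linear homologies are subcomplexes.
\end{proof}

We also use two facts from differential topology. First, in a manifold of dimension at least four, two finite systems of disjoint embedded arcs which agree near their endpoints, and are homotopic relative to them, are ambient isotopic. This follows from general position and isotopy extension \cite{Hi}. The second fact is the Whitney trick \cite[Theorem 6.6]{Mi}.

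\section{Result I: The Least Area of an Isotopy Class}

In dimension three, the inequalities in \eqref{easy} need not be equalities. For example, a curve in the boundary of a ball can span an orientable surface with less area than any disk. The next theorem shows that this gap disappears in higher dimensions.

\begin{thm}\label{formula}
Let $d\geq3$. Assume either that $m=d+1$, or that $m\geq d+3$ and $\Sigma$ is oriented. For any admissible chains $T_1,\dots,T_J$, the measure $\nu=\sum_j(p_j)_\#\|T_j\|$ is attainable. Consequently,
$$\Ai(\Sigma)=\Ah(\Sigma)=\sum_j\Ac(S_j).$$
\end{thm}

The last assertion follows from the first one and \eqref{easy}. By Lemma \ref{approx}, we may assume that the chains $T_j=\wh S_j+\partial W_j$ are simplicial, and we fix $\Omega$ and $K$ accordingly. For a $d$-simplex $\sigma$ of $K$, let $k_\sigma$ be the sum of the absolute values of the coefficients of all lifts of $\sigma$ in all the $T_j$. Then
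\begin{equation}\label{nu}
\nu=\sum_\sigma k_\sigma\,\mu_\sigma+\mu_{\Sigma\setminus\Omega},
\end{equation}
where $\mu_\sigma$ and $\mu_{\Sigma\setminus\Omega}$ are the area measures of the inclusions. We first reduce the theorem to a question about intersection points, and then answer this question in the two cases.

\subsection{Collapsing onto the skeleton.}

Suppose that $(x,y)\in\BR^i\times\BR^{m-i}$ are local coordinates in the interior of $M$. Let $\chi$ and $b$ be smooth functions with values in $[0,1]$, where $b$ is nonincreasing and equal to $1$ near $0$. Assume that $\chi(x)b(|y|)$ has compact support in the chart, and put
\begin{equation}\label{collapse}
c(x,y)=\bigl(x,\ (1-\chi(x)b(|y|))\,y\bigr).
\end{equation}
Replacing $\chi$ by $s\chi$ with $0\leq s<1$ gives an isotopy which converges smoothly to $c$. Hence $c\in\D$.

\begin{lem}\label{rank}
Let $L$ be a subcomplex of $K$ of dimension less than $d$. There is a constant $C$ with the following property. For each $\delta>0$, there is $\psi\in\D$ such that $|D\psi|\leq C$, $\psi$ is the identity outside the $\delta$-neighborhood of $L$, and $D\psi$ has rank less than $d$ on an open set $U\supset L$.
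\end{lem}

\begin{proof}
We add the simplices of $L$ in order of increasing dimension. Let $L=L'\cup\tau$ with $\partial\tau\subset L'$, and suppose that $\psi'$ and $U'$ have been found for $L'$. Fix coordinates near $\tau$, independent of $\delta$, in which $\tau$ is a full dimensional subset of $\{y=0\}$. Choose $\chi$ compactly supported in the open simplex and equal to $1$ near $\tau\setminus U'$. Take $b(r)=b_0(r/\rho)$ for a fixed cutoff $b_0$, and define $c$ by \eqref{collapse}.

For small $\rho$, the map $c$ is supported in the $\delta$-neighborhood of $\tau$ and away from $L'$. So it fixes $L$ pointwise. Its derivative is bounded by a constant times $1+\rho\sup|\nabla\chi|$, and hence by a constant independent of $\delta$ if $\rho$ is small. Put $\psi=\psi'\circ c$. Near a point of $L\cap U'$, the map $c$ takes values in $U'$. Near a point of $\tau\setminus U'$, it has rank $\dim\tau<d$. In both cases $D\psi$ has rank less than $d$.
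\end{proof}

Fix $\delta>0$, and apply the lemma to the $(d-1)$-skeleton of $K$ to get $\psi$ and $U$. We now take the usual handle decomposition associated with $K$: small balls around the vertices, thin tubular neighborhoods of what remains of the edges, and so on. An $i$-simplex $\tau$ gives a handle $H_\tau=D^i\times D^{m-i}$. Its core $D^i\times\{0\}$ lies in $\tau$, and its cocore is $\{0\}\times D^{m-i}$. The union $\Omega^+$ of all the handles is $\Omega$ with a thin outer collar attached, and the handle chain complex is the simplicial chain complex.

We choose the handles so thin that the following conditions hold.
\begin{itemize}
\item The handles of index less than $d$ lie in $U$.
\item If $\sigma\subset\Sigma$ is a $d$-simplex, then $\Sigma\cap H_\sigma$ is the core of $H_\sigma$. All other handles of index at least $d$ are disjoint from $\Sigma$.
\end{itemize}
Let $X$ be the union of the handles of index at most $d$.

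\begin{defn}
Let $\Sigma'$ be obtained from $\Sigma$ by an isotopy supported in the interior of $\Omega^+$. We say that $\Sigma'$ is in \emph{good position} if $\Sigma'\cap\Omega^+\subset X$ and if, in each $d$-handle $H_\sigma$, it avoids $D^d\times\partial D^{m-d}$ and meets the cocore transversally in at most $k_\sigma$ points.
\end{defn}

\begin{lem}\label{good}
If for each $\delta$ there is a $\Sigma'$ in good position, then $\nu$ is attainable.
\end{lem}

\begin{proof}
Extend the product coordinates $(x,y)$ of each $d$-handle a little beyond $|x|=1$, into the handles of lower index. By transversality, the part of $\Sigma'$ near the cocore of $H_\sigma$ consists of at most $k_\sigma$ graphs over a small disk $\{|x|\leq\rho\}$. Expand this disk to $D^d$ by an isotopy which moves $x$ radially outward. Cut the isotopy off in the extended part of the handle, and near $|y|=1$. Afterwards, $\Sigma'\cap H_\sigma$ consists of at most $k_\sigma$ graphs over the whole core. The rest of $\Sigma'\cap\Omega^+$ lies in the handles of lower index.

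Let $c$ be the composition of maps of the form \eqref{collapse}, one in each extended $d$-handle, which send these graphs onto the cores. The map $c$ preserves the union of the handles of lower index, and $\psi$ has rank less than $d$ there. Also, nothing outside $\Omega^+$ has been moved. Therefore
$$\mu_{\psi\circ c|\Sigma'}\ \leq\ \sum_\sigma k_\sigma\,\mu_{\psi|\sigma}+\mu_{\psi|\Sigma\setminus\Omega},$$
and the right side is attainable. Since $|D\psi|\leq C$ and $\psi$ is the identity outside the $\delta$-neighborhood of the $(d-1)$-skeleton, the right side tends to \eqref{nu} as $\delta\to0$.
\end{proof}

\subsection{Case A: Hypersurfaces.}

Let $m=d+1$. Let $\wt M$ be the universal cover of $M$, with deck group $G$. We denote preimages in $\wt M$ by tildes. Since $\wt M$ is simply connected, each component of $\wt\Sigma$ separates it into two sides. Hence we get a tree $\T$ with a $G$-action. Its vertices are the components of $\wt M\setminus\wt\Sigma$, which we call \emph{regions}, and its edges are the components of $\wt\Sigma$. The pair $(\wt\Omega,\wt\Sigma\cap\wt\Omega)$ has the same tree.

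For a vertex $v$, let $\omega_v$ be the orientation of $\T$ in which every edge points toward $v$. Let $\mathcal O$ be the set of orientations which differ from some $\omega_v$ on finitely many edges. Let $D(\omega,\omega')$ be the number of edges on which $\omega$ and $\omega'$ differ. Note that $D(\omega_v,\omega_w)=\dist(v,w)$.

\begin{lem}\label{retraction}
There is a $G$-equivariant map $r$ from $\mathcal O$ to the vertices of $\T$ such that $r(\omega_v)=v$ and $\dist(r(\omega),r(\omega'))\leq D(\omega,\omega')$.
\end{lem}

\begin{proof}
For a vertex $x$, put
$$R_\omega(x)=\sup_v\,\bigl(\dist(x,v)-D(\omega,\omega_v)\bigr).$$
Each term is an integer which is at most $D(\omega,\omega_x)$, so the supremum is attained. The function $R_\omega$ is $1$-Lipschitz and bounded below. For fixed $x$, all the terms have the same parity, and this parity changes when $x$ crosses an edge. Hence the values of $R_\omega$ at adjacent vertices differ by exactly $1$.

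Let $a$ be a vertex where $R_\omega$ is smallest. Given $x\neq a$, let $a'$ be the neighbor of $a$ in the direction of $x$. Then $R_\omega(a')=R_\omega(a)+1$. A vertex $v$ which attains $R_\omega(a')$ must be closer to $a$ than to $a'$. So $\dist(x,v)=\dist(x,a')+\dist(a',v)$, which gives $R_\omega(x)\geq R_\omega(a)+\dist(x,a)$. With the Lipschitz bound, we get
\begin{equation}\label{cone}
R_\omega(x)=R_\omega(a)+\dist(x,a)\quad\text{for all }x.
\end{equation}
Thus $a$ is unique, and we set $r(\omega)=a$. This map is equivariant. It satisfies $r(\omega_v)=v$, since $R_{\omega_v}=\dist(\cdot,v)$. Finally, let $a=r(\omega)$ and $\bar a=r(\omega')$. By \eqref{cone},
$$2\dist(a,\bar a)=(R_\omega-R_{\omega'})(\bar a)+(R_{\omega'}-R_\omega)(a)\leq 2D(\omega,\omega').\qedhere$$
\end{proof}

We now use the chains $T_j$ to assign a region to each top dimensional simplex. If the edge $e$ lies over $S_j$, then its stabilizer is a conjugate of the image of $\pi_1(S_j)$. So there are covering maps $q_e:\wt M\to\wh M_j$ over $M$ with $q_e^{-1}(\wh S_j)=e$ and $q_{ge}\circ g=q_e$ for $g\in G$. For any simplex $\sigma$ of $\wt K$, the assignment $e\mapsto q_e(\sigma)$ is a bijection from the edges over $S_j$ to the simplices of $\wh M_j$ which have the same image in $M$ as $\sigma$.

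Let $\tau$ be an $m$-simplex of $\wt K$, and let $v$ be the region containing its interior. Define $\omega(\tau)$ by starting from $\omega_v$ and reversing, for each $j$, those edges $e$ over $S_j$ for which $q_e(\tau)$ occurs in $W_j$. Finitely many edges are reversed, so $\omega(\tau)\in\mathcal O$. Put
$$u(\tau)=r(\omega(\tau)).$$
Both $\omega$ and $u$ are equivariant.

Suppose that $\tau$ and $\tau'$ share the $d$-face $\sigma$. The orientations $\omega(\tau)$ and $\omega(\tau')$ differ on an edge $e$ over $S_j$ exactly when $q_e(\sigma)$ occurs in the mod $2$ chain $\wh S_j+\partial W_j=T_j$. Writing $k_\sigma$ for the number attached to the image of $\sigma$ in $M$, we get $D(\omega(\tau),\omega(\tau'))=k_\sigma$. By Lemma \ref{retraction},
\begin{equation}\label{labels}
\dist(u(\tau),u(\tau'))\leq k_\sigma.
\end{equation}
If $\sigma\subset\partial\wt\Omega$, we let $\tau'$ stand for the outer side of $\sigma$. We put $\omega(\tau')=\omega_v$ and $u(\tau')=v$, where $v$ is the region containing the interior of $\sigma$. Then \eqref{labels} holds for the same reason.

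\medskip
\noindent{\bf Claim:} $\Sigma$ can be put in good position.

\begin{proof}
The $m$-handles are disjoint balls. The cocores of the $d$-handles are disjoint arcs which join these balls to each other or to $\partial\Omega^+$. We keep $\Sigma$ fixed and move the balls and the arcs.

For each $m$-simplex of $K$, choose one lift $\tau$ and a path in the interior of $\wt\Omega$ from $H_\tau$ to the region $u(\tau)$. Shrink the balls and carry them along the projections of these paths, which we may take embedded and disjoint. This gives an isotopy supported in the interior of $\Omega$. By equivariance, its lift carries every lifted ball $H_\tau$ into the region $u(\tau)$.

Let $Y$ be $\Omega^+$ with the interiors of the moved balls removed. Its preimage $\wt Y$ is simply connected. Consider the moved cocore of $H_\sigma$. A lift of it joins a point in the region $u(\tau)$ to a point in the region $u(\tau')$, where $\tau$ and $\tau'$ are the two sides of the lift of $\sigma$. The regions of $\wt\Omega$ remain connected after the balls are removed. So, by following the geodesic in $\T$, we find a path in $\wt Y$ with the same ends which crosses $\wt\Sigma$ transversally exactly $\dist(u(\tau),u(\tau'))$ times. If $\sigma\subset\partial\Omega$, we let this path finish along the outer half of the cocore, which is disjoint from $\wt\Sigma$.

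Project these paths to $Y$, one for each $d$-simplex of $K$. Since $\wt Y$ is simply connected, they are homotopic to the moved cocores relative to their endpoints. After a small perturbation, they are disjoint embedded arcs which agree with the moved cocores near their endpoints. Since $m\geq4$, an isotopy supported in the interior of $Y$ carries the moved cocores to the new arcs.

Let $\phi$ be the final diffeomorphism of the two isotopies together, and put $\Sigma'=\phi^{-1}(\Sigma)$. Then $\Sigma'$ avoids the $m$-handles. By \eqref{labels}, it meets the cocore of $H_\sigma$ transversally in at most $k_\sigma$ points. The faces $D^d\times\{\pm1\}$ of a $d$-handle lie in the $m$-handles or in $\partial\Omega^+$, so $\Sigma'$ avoids them as well.
\end{proof}

Together with Lemma \ref{good}, the claim proves Theorem \ref{formula} for hypersurfaces.

\subsection{Case B: Codimension at least three.}

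Let $m\geq d+3$. Here we use handle slides and the Whitney trick. Note that $\pi_1(X)\to\pi_1(M)$ is an isomorphism. Initially, the intersection numbers of $\wh S_j$ with the lifted cocores of the $d$-handles are the coefficients of the simplicial chain $\wh S_j$ over $\Omega$.

Let $\wh\tau$ be an oriented $(d+1)$-simplex of $W_j$, lying over $\tau$. Push the attaching sphere of $H_\tau$ slightly into $X$. If the push is small, the resulting sphere bounds a disk which is disjoint from the current position of $\Sigma$. Join $S_j$ to the sphere by an arc in the interior of $X$ whose lift runs from $\wh S_j$ to the lifted sphere belonging to $\wh\tau$. By general position, the interior of the arc avoids $\Sigma$, the disk and the cocores of the $d$-handles.

Form the connected sum of $S_j$ with the sphere along this arc. Since the codimension is at least two, the tube can be attached to match either orientation of the sphere. Pushing across the disk shows that this operation is an isotopy of $\Sigma$. It adds $\partial\wh\tau$ to the intersection numbers of the lift of $S_j$. We do this for all the simplices of all the $W_j$, counted with multiplicity. The intersection numbers of the lift of $S_j$ then become the coefficients of $T_j$.

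Suppose that this lift meets one lifted cocore in two points of opposite sign. Join them by an arc in the cocore and by an arc in the lift of $S_j\cap\Omega^+$. Since $\pi_1(\wh S_j)\to\pi_1(\wh M_j)$ is onto, we can choose the second arc so that the resulting loop is null-homotopic. Its projection then bounds a disk in the interior of $X$. Both $d$ and $m-d$ are at least $3$. So we may take the arcs and the disk embedded, with the interior of the disk disjoint from $\Sigma$ and from all the cocores of the $d$-handles. The Whitney trick, performed near this disk, removes the two points and creates no new ones.

After finitely many steps, $\Sigma$ meets the cocore of $H_\sigma$ in exactly $k_\sigma$ points. All the new parts of $\Sigma$ lie in the interior of $X$, so it is in good position. By Lemma \ref{good}, the proof of Theorem \ref{formula} is complete. \qed

\medskip
The formula also tells us when the minimization has a nonzero limit.

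\begin{cor}\label{zero}
Let $S$ be a connected closed hypersurface in a closed manifold $M$ of dimension at least $4$. Then $\Ai(S)=0$ if and only if $S$ separates $M$ and the fundamental group of one side maps onto $\pi_1(M)$.
\end{cor}

\begin{proof}
By the deformation theorem for a lifted triangulation, a cycle of sufficiently small mass in $\wh M$ is a boundary. So $\Ai(S)=0$ exactly when $\wh S$ bounds mod $2$. This forces $S$ to separate $M$, say into $M_+$ and $M_-$.

If $\wh S$ bounds, then one side of it in $\wh M$ is compact. The corresponding half of $\T$ is bounded, so $\T$ has a vertex of valence one, say over $M_-$. Then all vertices over $M_-$ have valence one, and there is only one vertex over $M_+$. This means that $\pi_1(M_+)\to\pi_1(M)$ is onto. Conversely, if there is only one vertex over $M_+$, then each region over $M_-$ has a single edge and the same stabilizer as that edge. So such a region descends to a compact side of $\wh S$.
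\end{proof}

\section{Result II: Meeks-Simon-Yau Regularity Theorem}

For surfaces in $3$-manifolds, the regularity of the limit of a minimizing sequence is the main theorem of \cite{MSY}. We now prove it in all higher dimensions. Strict mean convexity means that the mean curvature vector of $\partial M$ points strictly inward.

\begin{thm}\label{regularity}
Let $\Sigma$ be as in Theorem \ref{formula}. Every minimizing sequence has a subsequence which converges as varifolds, and every such limit $V$ has the following properties.
\begin{enumerate}
\item[(a)] Near each interior point of $M$, $V$ is a finite sum of varifolds of area minimizing integral currents.
\item[(b)] Suppose that $m=d+1$ and that $\partial M$ is empty or strictly mean convex. Then there is a compact set $Z$ in the interior of $M$ such that $\spt V\setminus Z$ is a smooth embedded minimal hypersurface with boundary $\Gamma$. The set $Z$ is empty if $d\leq6$, and has Hausdorff dimension at most $d-7$ otherwise. The support of $V$ meets $\partial M$ only in $\Gamma$. Off $Z$, the multiplicity of $V$ is a locally constant positive integer, and it equals one near $\Gamma$.
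\end{enumerate}
\end{thm}

In higher codimension, each summand in (a) is smooth outside a closed set of dimension at most $d-2$ by Almgren's theorem \cite{Al,DS}.

\begin{proof}
Let $\Sigma_i$ be a minimizing sequence. The areas are bounded, so we may assume that $\Sigma_i\to V$. The isotopy from $\Sigma$ to $\Sigma_i$ lifts to each $\wh M_j$ and moves $\wh S_j$ to an admissible chain $\wh S_{j,i}$. By Theorem \ref{formula},
$$\epsilon_i=\sum_j\bigl(\M(\wh S_{j,i})-\Ac(S_j)\bigr)\longrightarrow0.$$

\smallskip
\noindent{\em Step 1: Splitting into almost minimizing pieces.}
Let $B=B_{2\rho}$ be a small geodesic ball in the interior of $M$. Its preimage in $\wh M_j$ is a disjoint union of copies of $B$. We call the part of $\wh S_{j,i}$ in one such copy a \emph{piece}, and we view it as a submanifold of $B$. For each $i$, there are finitely many nonempty pieces $P_i^\alpha$, and their disjoint union is $\Sigma_i\cap B$.

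The pieces are oriented. In higher codimension, this is part of the hypothesis. For hypersurfaces, fix a lift $\wt B\subset\wt M$ of $B$. The pieces are the intersections of $\wt B$ with the different components of $\wt\Sigma_i$, and we orient each of them as the boundary of one side of that component.

Define the \emph{defect} of a piece $P$ by
$$\Delta(P)=\M(P)-\inf_W\M(P+\partial W),$$
where $W$ runs over the integral currents with compact support in $B$. We may modify all the pieces at once, each in its own copy of $B$, and the resulting chains are admissible. For hypersurfaces we reduce them mod $2$, which does not increase mass. Hence
\begin{equation}\label{defect}
\sum_\alpha\Delta(P_i^\alpha)\leq\epsilon_i.
\end{equation}

\smallskip
\noindent{\em Step 2: Only boundedly many pieces matter.}
Let $P$ be a piece, and put $f(s)=\|P\|(B_s)$. Replace the part of $P$ in $B_s$ by an isoperimetric filling of its boundary. For almost every $s$, this gives
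$$f(s)\leq\Delta(P)+Cf'(s)^{d/(d-1)}.$$
If $f(\rho)>2\Delta(P)$, then $(f^{1/d})'$ is bounded below by a positive constant on $(\rho,2\rho)$. In that case $\M(P)\geq c\rho^d$ for a constant $c>0$. So, by \eqref{defect}, the pieces of mass less than $c\rho^d$ have total area at most $2\epsilon_i$ in $B_\rho$. The number of the other pieces is bounded independently of $i$.

Pass to a subsequence along which this number is constant and each of these pieces converges weakly in $B$ to an integral current $P^\alpha$. The defects tend to zero. So the usual cut and paste argument (the proof of \cite[Theorem 34.5]{Si}) shows that $P^\alpha$ is area minimizing in $B$ and that $\|P_i^\alpha\|\to\|P^\alpha\|$. Weak convergence together with convergence of the mass measures implies varifold convergence. Thus, in $B_\rho$, $V$ is the sum of the varifolds of the $P^\alpha$. This proves (a).

\smallskip
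\noindent{\em Step 3: Embeddedness.}
Let $m=d+1$. Each $P_i^\alpha$ is the boundary in $B$ of a set $E_i^\alpha$. After passing to a subsequence, these sets converge in $L^1$ to a set $E^\alpha$ with boundary $P^\alpha$. An area minimizing boundary is a smooth embedded hypersurface outside a closed set of dimension at most $d-7$, which is empty for $d\leq6$ \cite[Section 37]{Si}.

Two components of $\wt\Sigma_i$ are disjoint, and each separates $\wt M$. So a side of one is contained in a side of the other. It follows that for each pair $\alpha,\beta$ we have $E^\alpha\subset E^\beta$, after replacing one or both sets by their complements if necessary. By the strong maximum principle, $\spt P^\alpha$ and $\spt P^\beta$ coincide near any common point at which both are smooth. Hence, outside the singular sets of the finitely many $P^\alpha$, the varifold $V$ is locally an integer multiple of one smooth minimal hypersurface.

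\smallskip
\noindent{\em Step 4: The boundary.}
Extend $M$ by a thin outer collar. By strict mean convexity, the nearest point retraction of the extension onto $M$ does not increase $d$-dimensional area. So \eqref{defect} also holds for a small ball $B$ of the extension centered on $\partial M$. We choose $B$ so that $B\cap\Gamma$ is empty or connected. Then at most one piece has boundary in $B$, and we count it among the large pieces. Step 2 now applies as before.

The limits $P^\alpha$ are supported in $M$ and are stationary away from their boundaries. By the maximum principle for varifolds \cite{Wh3}, the limits without boundary do not touch $\partial M$, and the remaining limit $P$ touches it only along $\Gamma$. The current $P$ is area minimizing, has boundary $\Gamma$ in $B$, and has multiplicity one because it bounds a set in the interior of $M$. By the boundary regularity theorem of Hardt and Simon \cite{HS} (see \cite{St} for Riemannian metrics), $\spt P$ is a smooth hypersurface near $\Gamma$, either with boundary $\Gamma$ or containing $\Gamma$ in its interior. The maximum principle excludes the second possibility. This proves (b).
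\end{proof}

The theorems of \cite{MY1,MY2,FHS} apply to \emph{every} least area map, and not only to one which is obtained as a limit of embeddings. The same is true here.

\begin{cor}\label{embedded}
Let $M$ and $\Sigma$ be as in Theorem \ref{regularity}(b). Let $\nu$ be either $\sum_j(p_j)_\#\|T_j\|$ for admissible chains $T_j$ of least mass, or $\mu_f$ for a Lipschitz map $f$ of least area in the homotopy class of $\Sigma$. Then $\nu$ is the limit of the area measures of a minimizing sequence in the isotopy class of $\Sigma$. In particular, $\spt\nu$ is an embedded minimal hypersurface as in Theorem \ref{regularity}(b). Off the singular set, any two of its local sheets which meet must coincide, whether they come from the same component of $\Sigma$ or from different ones.
\end{cor}

\begin{proof}
A least area map $f$ lifts to admissible chains $T_j$ with $\sum_j(p_j)_\#\|T_j\|\leq\mu_f$. So in both cases $\nu$ is attainable and $\nu(M)=\Ai(\Sigma)$, by Theorem \ref{formula}. A limit $\mu\leq\nu$ of area measures in the isotopy class has $\mu(M)\geq\Ai(\Sigma)$. Hence $\mu=\nu$, and the sequence is minimizing.
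\end{proof}

\begin{rmk}
For hypersurfaces, the interior regularity is local. Let $\Sigma_i$ be properly embedded hypersurfaces of bounded area in an open set $O$. Suppose that isotopies with compact support in $O$ can lower $|\Sigma_i|$ by at most $\epsilon_i$, where $\epsilon_i\to0$. Apply Theorem \ref{formula} in a closed ball slightly larger than $B$ whose boundary is transverse to $\Sigma_i$. The isotopies in its proof are supported in the interior of that ball. So \eqref{defect} holds, with the pieces given by the components of $\Sigma_i$ in the larger ball, and Steps 2 and 3 apply without change.
\end{rmk}

\section{Result III: The Embedded Plateau Problem}

For an unknotted curve in $\BR^3$, minimizing among maps of the disk, among embedded disks, and among all orientable surfaces are three different problems. The least area disk need not be embedded, even if the curve lies in the boundary of a mean convex domain \cite{Co1}. A minimizer among embedded disks may run into its own boundary \cite{Co2}. In higher dimensions, the three problems have the same infimum.

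\begin{thm}\label{plateau}
Let $d\geq3$, and let $\Sigma\subset\BR^{d+1}$ be a compact connected oriented smooth hypersurface with connected nonempty boundary $\Gamma$. Suppose that $\pi_1(\Sigma\setminus\Gamma)$ maps onto the commutator subgroup of $\pi_1(\BR^{d+1}\setminus\Gamma)$. Then the infimum of area among hypersurfaces isotopic to $\Sigma$ relative to $\Gamma$ is the least mass of an integral current with boundary $\Gamma$. In particular, this holds whenever $\Sigma$ is a smoothly embedded $d$-ball.
\end{thm}

\begin{proof}
If $\Sigma$ is a ball, then $\Gamma$ is unknotted and $\pi_1(\BR^{d+1}\setminus\Gamma)=\BZ$. So the hypothesis holds in this case. In general, every competitor is an integral current with boundary $\Gamma$, which gives one inequality.

Let $T$ be an integral current of least mass with boundary $\Gamma$, and fix $\epsilon>0$. We have $T=\Sigma+\partial[\![f]\!]$ for a compactly supported integer valued $BV$ function $f$. Truncating $f$ at large levels changes $\partial[\![f]\!]$ by a current of small mass. Once $f$ is bounded, we may set it equal to zero in a thin tube around $\Gamma$, again at a small cost, since the boundary of the tube has small area. So there is a bounded $f$ of this kind which vanishes near $\Gamma$ and satisfies
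$$\M(\Sigma+\partial[\![f]\!])\leq\M(T)+\epsilon.$$

Let $M$ be a large ball with a much thinner open tube around $\Gamma$ removed. Then $f$ vanishes near $\partial M$, and we may assume that $|\Sigma\setminus M|<\epsilon$. By the hypothesis, the cover $\wh M$ belonging to $S=\Sigma\cap M$ is the infinite cyclic cover. Let $h$ be the integer valued function on $\wh M$ which jumps by one across each lift of $S$, normalized so that $\wh S$ is the relative boundary of $\{h>0\}$. A generator of the deck group increases $h$ by one.

Lift $f$ to $\wh M$. Since $f$ is bounded, the sets $\{h+f>0\}$ and $\{h>0\}$ agree outside a compact subset of the interior of $\wh M$. So the relative boundary of $\{h+f>0\}$ is admissible. Its translates are the relative boundaries of the sets $\{h+f>k\}$, $k\in\BZ$. By the coarea formula, its mass equals the variation of $h+f$ over a fundamental domain, which is $\M(S+\partial[\![f]\!])$. Thus $\Ac(S)\leq\M(T)+\epsilon$.

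By Theorem \ref{formula}, an isotopy supported in the interior of $M$ moves $\Sigma$ to a hypersurface of area at most $\M(T)+3\epsilon$.
\end{proof}

\begin{rmk}
In the setting of Theorem \ref{plateau}, a minimizing sequence of embedded balls is also a minimizing sequence of integral currents. So it subconverges to an absolutely area minimizing hypersurface, which is smooth near $\Gamma$ by \cite{HS}. The limit is a ball only when this absolute minimizer happens to be one.
\end{rmk}

\section{Example: Codimension Two}

In codimension two, sheets can be hooked around each other along a set of dimension $d-1$. We show that isotopies cannot undo such a hook cheaply.

Let $B\subset\BR^3$ be the closed ball of radius $\sqrt2$ centered at the origin, with coordinates $x,y,z$. Let $a_\pm=(\pm1,0,1)$ and $b_\pm=(0,\pm1,-1)$. For a small $\eta>0$, let $\alpha$ be the broken line from $a_-$ through $(0,0,-\eta)$ to $a_+$. Let $\beta$ be the broken line from $b_-$ through $(0,0,\eta)$ to $b_+$. Round the two corners slightly. The arcs $\alpha$ and $\beta$ are disjoint, and they form a clasp.

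Let $d\geq2$, and let $Q$ be a flat $(d-1)$-torus of volume one. Put
$$M=B\times Q,\qquad \Sigma=(\alpha\times Q)\cup(\beta\times Q).$$
Then $\partial M$ is strictly mean convex and $\Sigma$ is orientable. Let $N\subset B$ be the union of the four segments from the origin to $a_\pm$ and $b_\pm$. No two of these segments are collinear.

\begin{thm}\label{clasp}
We have $\Ah(\Sigma)\leq4<4\sqrt2=\Ai(\Sigma)$. The area measures of every minimizing sequence converge to the area measure of $N\times Q$. In particular, the conclusions of Theorems \ref{formula} and \ref{regularity}(a) are false in codimension two.
\end{thm}

\begin{proof}
The two straight chords give $\Ah(\Sigma)\leq4$. Letting $\eta\to0$ gives $\Ai(\Sigma)\leq4\sqrt2$. Now let $\Sigma'=S'_1\cup S'_2$ be isotopic to $\Sigma$, where $S'_1$ corresponds to $\alpha\times Q$.

\medskip
\noindent{\bf Claim:} For almost every $t\in(-1,1)$ and $q\in Q$, the disk $D_{t,q}=(B\cap\{z=t\})\times\{q\}$ meets $\Sigma'$ in at least two points.
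\medskip

Close up $\alpha$ and $\beta$ by arcs in the upper and lower caps of $\partial B$ cut off by $\{z=t\}$. The two closed curves have linking number $\pm1$. If the circle $\partial B\cap\{z=t\}$ were null-homotopic in $B\setminus(\alpha\cup\beta)$, then Dehn's lemma would give an embedded disk separating the two closed curves, which is impossible. Hence $\partial D_{t,q}$ is essential in $M\setminus\Sigma$, and so also in $M\setminus\Sigma'$. Thus $D_{t,q}$ meets $\Sigma'$. The mod $2$ intersection number is zero, as it is for $\Sigma$. The claim follows for all transverse disks.

Let $dq$ be the volume form of $Q$. Define a vector $w=(w_x,w_y,w_z)$ at each point of $\Sigma'$ by requiring that $dF\wedge dq$ restricts to $w\cdot\nabla F$ times the area form, for each smooth function $F$ on $\BR^3$. Then $|w|\leq1$. With suitable orientations, Stokes' theorem gives
\begin{equation}\label{stokes}
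\int_{S'_1}w\cdot\nabla F=F(a_+)-F(a_-),\qquad \int_{S'_2}w\cdot\nabla F=F(b_+)-F(b_-).
\end{equation}
By the claim and the area formula, for each continuous $g\geq0$,
\begin{equation}\label{twice}
\int_{\Sigma'}g(z)|w_z|\ \geq\ 2\int_{-1}^1g(t)\,dt.
\end{equation}
Therefore
\begin{equation}\label{lower}
\sqrt2\,|\Sigma'|\ \geq\ \int_{S'_1}(w_x+|w_z|)+\int_{S'_2}(w_y+|w_z|)\ \geq\ 2+2+4.
\end{equation}
This proves that $\Ai(\Sigma)=4\sqrt2$.

Now take a minimizing sequence. Push the area measures of its two components forward by the map $p\mapsto(p,w(p))$, and let $\lambda_1$ and $\lambda_2$ be subsequential limits. They satisfy \eqref{stokes} and \eqref{twice}, and equality holds in \eqref{lower}. Hence $w=(1,0,\pm1)/\sqrt2$ almost everywhere for $\lambda_1$, and $w=(0,1,\pm1)/\sqrt2$ almost everywhere for $\lambda_2$. Moreover, \eqref{twice} is an equality for every $g$.

Taking $F=x\varphi(y)$ in \eqref{stokes} shows that $y=0$ on the support of $\lambda_1$. Next, put $\ell=z-x$. Then $w\cdot\nabla\ell\leq0$ almost everywhere for $\lambda_1$, and $\ell(a_\pm)\geq0$. Let $\varphi$ be smooth, zero on $[0,\infty)$, and with $\varphi'>0$ on $(-\infty,0)$. Taking $F=\varphi(\ell)$ shows that $w\cdot\nabla\ell=0$ almost everywhere on $\{\ell<0\}$. Taking $F=x\varphi(\ell)$ then gives $\int\varphi(\ell)w_x\,d\lambda_1=0$. So $\lambda_1(\{\ell<0\})=0$. The same argument applies to $z+x$. Hence $z\geq|x|$ on the support of $\lambda_1$. Likewise, $x=0$ and $z\leq-|y|$ on the support of $\lambda_2$.

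The projection of $S'_1$ to the variables $(x,q)$ has degree one over $(-1,1)\times Q$ and degree zero elsewhere. So the image of $w_x\lambda_1$ under this projection is the volume measure of $[-1,1]\times Q$. Using the equality in \eqref{twice} with $g(t)=\max(t,0)$, we get
$$\int z\,w_x\,d\lambda_1=\int z\,|w_z|\,d\lambda_1=1=\int|x|\,w_x\,d\lambda_1.$$
Hence $z=|x|$ on the support of $\lambda_1$. Since $w_x=1/\sqrt2$, the limit of the area measures of the first components is the area measure of the upper half of $N\times Q$. By symmetry, the second components give the lower half.

Finally, $N\times Q$ contains no smooth $d$-dimensional disk through a point of $\{0\}\times Q$. A finite sum of area minimizing currents with this support would have a summand which is smooth at some such point, because the singular sets have dimension at most $d-2$. So the conclusion of Theorem \ref{regularity}(a) fails.
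\end{proof}

\begin{rmk}
For $d=2$, this is an example of two annuli in the $4$-manifold $B^3\times S^1$. The obstruction is not homological: the loop $\partial D_{t,q}$ is essential in the complement of $\Sigma$, although its disk has zero intersection number with each component. In Case B of Theorem \ref{formula}, such loops cause no trouble because a Whitney disk can be moved off $\Sigma$. In Case A, the tree already records all the crossings which an arc is forced to make.
\end{rmk}

\begin{thebibliography}{NSSS}

\bibitem[Al]{Al} F. J. Almgren, {\em Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem[AS]{AS} F. J. Almgren and L. Simon, {\em Existence of embedded solutions of Plateau's problem}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 6} (1979), 447--495.

\bibitem[Ba]{Ba} H.-J. Bandelt, {\em Retracts of hypercubes}, J. Graph Theory {\bf 8} (1984), 501--510.

\bibitem[Co1]{Co1} B. Coskunuzer, {\em Examples of area minimizing surfaces in $3$-manifolds}, arXiv:1210.4356.

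\bibitem[Co2]{Co2} B. Coskunuzer, {\em Embedded Plateau problem}, Trans. Amer. Math. Soc. {\bf 364} (2012), 1211--1224.

\bibitem[DS]{DS} C. De Lellis and E. Spadaro, {\em Regularity of area minimizing currents III: blow-up}, Ann. of Math. {\bf 183} (2016), 577--617.

\bibitem[Du]{Du} M. J. Dunwoody, {\em The accessibility of finitely presented groups}, Invent. Math. {\bf 81} (1985), 449--457.

\bibitem[Fe]{Fe} H. Federer, {\em Geometric Measure Theory}, Springer, 1969.

\bibitem[FHS]{FHS} M. Freedman, J. Hass and P. Scott, {\em Least area incompressible surfaces in $3$-manifolds}, Invent. Math. {\bf 71} (1983), 609--642.

\bibitem[HS]{HS} R. Hardt and L. Simon, {\em Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. {\bf 110} (1979), 439--486.

\bibitem[Hi]{Hi} M. W. Hirsch, {\em Differential Topology}, Springer, 1976.

\bibitem[La]{La} U. Lang, {\em Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. {\bf 5} (2013), 297--331.

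\bibitem[MSY]{MSY} W. H. Meeks, L. Simon and S.-T. Yau, {\em Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. {\bf 116} (1982), 621--659.

\bibitem[MY1]{MY1} W. H. Meeks and S.-T. Yau, {\em The classical Plateau problem and the topology of three-dimensional manifolds}, Topology {\bf 21} (1982), 409--442.

\bibitem[MY2]{MY2} W. H. Meeks and S.-T. Yau, {\em The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. {\bf 179} (1982), 151--168.

\bibitem[Mi]{Mi} J. Milnor, {\em Lectures on the $h$-Cobordism Theorem}, Princeton University Press, 1965.

\bibitem[NSSS]{NSSS} G. Niblo, M. Sageev, P. Scott and G. A. Swarup, {\em Minimal cubings}, Internat. J. Algebra Comput. {\bf 15} (2005), 343--366.

\bibitem[Si]{Si} L. Simon, {\em Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. {\bf 3}, 1983.

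\bibitem[St]{St} S. Steinbr\"uchel, {\em Boundary regularity of minimal oriented hypersurfaces on a manifold}, ESAIM Control Optim. Calc. Var. {\bf 28} (2022).

\bibitem[WWZ]{WWZ} T. Wang, Z. Wang and X. Zhou, {\em Equivariant min-max theory and the spherical Bernstein problem in $\mathbb S^4$}, arXiv:2602.03984.

\bibitem[Wh1]{Wh1} B. White, {\em Existence of least-area mappings of $N$-dimensional domains}, Ann. of Math. {\bf 118} (1983), 179--185.

\bibitem[Wh2]{Wh2} B. White, {\em Mappings that minimize area in their homotopy classes}, J. Differential Geom. {\bf 20} (1984), 433--446.

\bibitem[Wh3]{Wh3} B. White, {\em The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. {\bf 18} (2010), 421--432.

\end{thebibliography}

\end{document}
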